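\documentclass{amsproc}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\K{{\mathbb K}}
\def\P{{\mathbb P}}
\def\Z{{\mathbb Z}}
\def\cA{{\mathcal A}}
\def\cD{{\mathcal D}}
\def\cG{{\mathcal G}}
\def\cM{{\mathcal M}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\cY{{\mathcal Y}}
\def\fb{{\mathfrak b}}
\def\fg{{\mathfrak g}}
\def\fh{{\mathfrak h}}
\def\fl{{\mathfrak l}}
\def\fm{{\mathfrak m}}
\def\fn{{\mathfrak n}}
\def\fs{{\mathfrak s}}
\def\fL{{\mathfrak L}}
\def\hg{\widehat{\mathfrak g}}
\def\hG{\widehat{G}}
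\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[A geometric characterization of moduli of bundles]{Manifolds with $\P^1$-fibrations of affine type: a geometric characterization of moduli spaces of bundles on curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a complex projective manifold which is chain connected by the fibers of some conic bundles or, more generally, of almost holomorphic $\P^1$-fibrations. We prove that if the intersection numbers of the fibers with the relative anticanonical classes form a Cartan matrix of affine type, then $X$ is birational to a quotient of a moduli space of principal bundles with level structure on a curve, and the fibrations are the Hecke fibrations at a point. The curve and the group are constructed from $X$. The result holds for every affine type, twisted or untwisted.
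\end{abstract}

\maketitle

\section{Introduction}

Two classes of varieties attached to a simple algebraic group $G$ carry $\P^1$-fibrations indexed by the nodes of a Dynkin diagram. For the complete flag manifold $G/B$ the diagram is that of $G$. For the moduli space of $G$-bundles on a curve, with a flag at one point, it is the affine diagram, and the extra fibration comes from Hecke modifications.

In the first case the fibrations determine the variety. Occhetta, Sol\'a Conde, Watanabe and Wi\'sniewski \cite{OSWW} proved that a Fano manifold is a complete flag manifold as soon as all its elementary contractions are smooth $\P^1$-fibrations. They were motivated by the Campana--Peternell conjecture, a proof of which has since been announced by Jiang and Li \cite{JL}. Grojnowski and Shepherd-Barron \cite{GS} extended the theorem to an arbitrary base. They showed that everywhere smooth $\P^1$-fibrations of a projective variety always have a Cartan matrix of finite type, and that conic bundles still define a generalized Cartan matrix. This leads to the following problem.

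\begin{question}\label{q:main}
Which projective manifolds carry generically smooth $\P^1$-fibrations whose Cartan matrix is not of finite type?
\end{question}

Here the matrix cannot determine the variety, since moduli spaces of bundles vary with the curve and have unbounded dimension. We show that in affine type these spaces and their quotients are the only solutions.

A {\it ruling} of a projective manifold $X$ is a smooth proper morphism $\pi:X^\circ\to Y$ with fibers $\P^1$, defined on a dense open subset of $X$. For instance, every conic bundle gives a ruling. Given rulings $\pi_1,\dots,\pi_n$, let $\Gamma_i$ be a general fiber of $\pi_i$, and let $T_i=\cO_X(-K_i)\subset T_X$ be the saturated subsheaf tangent to the fibers. The {\it Cartan matrix} of the rulings is
$$\cA=(a_{ij}),\qquad a_{ij}=-K_j\cdot\Gamma_i .$$
The rulings {\it connect} $X$ if two general points of $X$ can be joined by a chain of fibers.

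A {\it Hecke datum} $(C,\infty,\cG)$ consists of a smooth connected projective curve $C$, a point $\infty\in C$, and a smooth affine group scheme $\cG$ over $C$ with connected fibers. We require that the generic fiber be absolutely simple and simply connected, and that $\cG$ be an Iwahori group scheme at $\infty$. Let $\cM$ be the moduli stack of $\cG$-torsors. Enlarging the Iwahori subgroup to the minimal parahoric subgroups properly containing it, one obtains $\P^1$-fibrations $\cM\to\cM_i$, whose fibers are the {\it Hecke lines} of type $i$. Their Cartan matrix is affine, and we call it the {\it type} of the datum.

\begin{theorem}\label{thm:main}
Let $X$ be a complex projective manifold, connected by rulings $\pi_1,\dots,\pi_n$ whose Cartan matrix $\cA$ is indecomposable of affine type. Then there exist a Hecke datum $(C,\infty,\cG)$ of type $\cA$ and a group $N$ of outer automorphisms of the pair $(C\setminus\{\infty\},\cG)$, acting on $\cM$, such that $X$ is birational to $\cM/N$ and the $\pi_i$ are induced by the Hecke fibrations.

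More precisely, there are a dense open substack $\cM'\subset\cM$ and a dominant morphism $\varphi:\cM'\to X$ such that:
\begin{enumerate}
\item two points of $\cM'$ have the same image if and only if they lie in the same $N$-orbit;
\item $\varphi$ maps a general Hecke line of type $i$ birationally onto a fiber of $\pi_i$.
\end{enumerate}
\end{theorem}

Nothing is assumed about the dimension of $X$, its Picard number, the positivity of $-K_X$ or the singular fibers. The hypotheses hold for any smooth compactification of the space of regularly stable $G$-bundles with a flag at one point, on a curve of large genus. They are preserved by finite quotients which respect the rulings and are \'etale in codimension one. This accounts for the group $N$, whose elements may move the curve or change the level structure. The smallest example is a quartic del Pezzo surface with two conic bundles satisfying $\Gamma_1\cdot\Gamma_2=2$. It has type ${\rm A}_1^{(1)}$, and it is well known to be a moduli space of parabolic bundles on $\P^1$.

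The theorem is an arithmeticity statement. We show that $X$ is birationally a quotient of an affine flag variety, and that the group by which one divides is defined over the function field of a curve.

Section \ref{sec:models} describes the infinite dimensional homogeneous model of $X$. In Section \ref{sec:flat} we construct a principal bundle over $X$ on which a loop algebra acts by vector fields. The construction proceeds order by order, in the manner of Tanaka \cite{Ta}, and most obstructions vanish because they have negative degree on rational curves, an idea due to Hwang and Mok \cite{HM}. In Section \ref{sec:BS} we integrate the action by means of Bott-Samelson varieties, which are also the main tool of \cite{OSWW}. The curve is extracted from the stabilizer of a point in Section \ref{sec:curve}. For subalgebras of a loop algebra such a construction goes back to Ostapenko \cite{Os} (see also \cite{Ab}). Our stabilizer may also reparametrize the loop, and this calls for a further argument. The proof is completed in Section \ref{sec:moduli}, and Section \ref{sec:cons} gives two consequences.

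\begin{notation}\label{not:main}
We work over $\C$. Until the end of Section \ref{sec:moduli}, the manifold $X$ and the rulings $\pi_i:X_i^\circ\to Y_i$ satisfy the hypotheses of Theorem \ref{thm:main}. Each $T_i$ is invertible, and is a subbundle of $T_X$ outside a subset of codimension two. The curve $\Gamma_i$ has trivial normal bundle and avoids any given subset of codimension two.
\end{notation}

\section{Homogeneous models}\label{sec:models}

In this section we attach to $\cA$ a Lie algebra and a group, and compute the cohomology needed later. We refer to \cite{Ka} and \cite{PR} for affine algebras and loop groups.

\subsection{Loop algebras and loop groups}

Let $Q=\bigoplus\Z\alpha_i$ be the root lattice, with $\langle\alpha_j,\alpha_i^\vee\rangle=a_{ij}$ and height function $\hgt$. Let $\delta$ be the primitive positive imaginary root, and $r\in\{1,2,3\}$ the order of twisting of $\cA$. A positive combination of the $\alpha_i^\vee$ vanishes on $Q$, and their common kernel is $\Z\delta$. Therefore
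\begin{equation}\label{eq:affine}
\gamma\in Q\setminus\Z\delta\quad\Longrightarrow\quad\langle\gamma,\alpha_i^\vee\rangle>0\ \mbox{ for some }i.
\end{equation}

\begin{notation}
Consider the derived Kac--Moody algebra of $\cA$ modulo its center. With its grading by height it has the form $\bigoplus_k\fg_kz^k$, where $\fg$ is a simple Lie algebra of dimension $d$ graded by $\Z/h$, and $h=r\hgt\delta$ (see \cite[Chapter 8]{Ka}). Let $\fL$ be its completion in $\fg((z))$. This is an absolutely simple Lie algebra of dimension $d$ over
$$\K=\C((t)),\qquad t=z^h,$$
and multiplication by $t$ shifts weights by $r\delta$. We set
$$\hg=\fL\rtimes\C[[t]]\,z\partial_z ,$$
giving $t^kz\partial_z$ the weight $kr\delta$. The action of $\hg$ on $\K$ is a homomorphism $\rho:\hg\to t\C[[t]]\partial_t$ with kernel $\fL$. We write $\hg_\gamma$ for the weight spaces, and $\hg=\fn\oplus\fb$ for the decomposition into the parts of negative and of nonnegative height.
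\end{notation}

The algebra $\fn$ is generated by the Chevalley generators $f_i$, of weight $-\alpha_i$. By the Gabber--Kac theorem \cite[Theorem 9.11]{Ka}, its defining relations are
\begin{equation}\label{eq:serre}
(\ad f_i)^{1-a_{ij}}f_j=0 .
\end{equation}
Here and below $(i,j)$ runs over the ordered pairs of distinct indices, of which we keep only the one with $i<j$ when $a_{ij}=0$. We put $\sigma_{ij}=(1-a_{ij})\alpha_i+\alpha_j$.

The weight zero part of $\hg$ is the Lie algebra of the torus $T={\rm Hom}(Q,\C^*)$. Let $B=T\ltimes\exp(\hg_{>0})$, where the subscript refers to height, and let $P_i$ be generated by $B$ and $\exp(\C f_i)$. These are pro-algebraic groups of automorphisms of $\fL$, each automorphism being semilinear over a continuous automorphism of $\K$. We have $P_i/B\simeq\P^1$. Let $\hG$ be the group generated by the $P_i$. If $G$ is the simply connected $\K$-group with Lie algebra $\fL$, and $I\subset G(\K)$ is the Iwahori subgroup with Lie algebra $\fb\cap\fL$, then
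$$\hG=\Ad G(\K)\cdot B,\qquad \hG/B=G(\K)/I=:\Fl .$$
The affine flag variety $\Fl$ is the homogeneous model of $X$.

\begin{lemma}\label{lem:burnside}
Fix an integer $k_0$. The associative algebra generated by the operators $\ad x$, with $x\in\fL$ homogeneous of height at most $k_0$, contains $\End(\fg)_kz^k$ for all $k\ll0$.
\end{lemma}

\begin{proof}
By Burnside's theorem, $\End(\fg)$ is spanned by finitely many nonempty products of operators $\ad x$ with $x\in\fg$ homogeneous. If such a product has degree $k$ modulo $h$ and $k\ll0$, we can distribute $z^k$ among its factors so that each of them lies in $\ad\fL$ and has height at most $k_0$.
\end{proof}

\subsection{Deformations of the Serre relations}

For $\gamma\in Q$ consider the complex
\begin{equation}\label{eq:complex}
0\longrightarrow\hg_\gamma\stackrel{d^0}{\longrightarrow}\bigoplus_i\hg_{\gamma-\alpha_i}\stackrel{d^1}{\longrightarrow}\bigoplus_{(i,j)}\hg_{\gamma-\sigma_{ij}},
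\end{equation}
where $d^0(c)=([c,f_i])_i$, and $d^1$ is the linearization of the left hand sides of (\ref{eq:serre}) at $(f_1,\dots,f_n)$. The first assertion below is closely related to computations of Feigin and Fialowski \cite{FF}. It is the reason for adding derivations to $\fL$.

\begin{lemma}\label{lem:cohom}
If $\hgt\gamma>0$, the sequence (\ref{eq:complex}) is exact. If moreover $\gamma\in\Z\delta$, then $d^1$ is surjective.
\end{lemma}

\begin{proof}
The ideal $\fn'=[\fn,\fn]$ is a Lie algebra over $\C[t^{-1}]$, and $\K\otimes_{\C[t^{-1}]}\fn'=\fL$. An element of $\hg$ commuting with $\fn'$ kills $t^{-1}$, so it lies in the center of $\fL$ and is zero. In particular $d^0$ is injective.

An element of $\ker d^1$ is the same thing as a derivation $a:\fn\to\hg$ of weight $\gamma$. It maps $\fn'$ into $\fL$. For $x,y\in\fn'$, the map $b(x)=a(t^{-1}x)-t^{-1}a(x)$ satisfies
$$b([x,y])=[b(x),y]=[x,b(y)].$$
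By the second equality $b$ respects $\K$-linear relations, so it extends $\K$-linearly to $\fL$. The extension commutes with $\ad\fL$, hence is a scalar. This scalar has weight $\gamma-r\delta$. Thus it vanishes unless $\gamma=kr\delta$ with $k\geq1$, and in that case we make it vanish by subtracting from $a$ a multiple of $\ad(t^kz\partial_z)$. Now $a|_{\fn'}$ extends to a $\K$-linear derivation of $\fL$, which is inner. Subtracting it, we may assume that $a|_{\fn'}=0$. Then every $a(f_i)$ commutes with $\fn'$, and $a=0$. This proves exactness.

Let $\gamma=k\delta$. Since $\sigma_{ij}$ is not a root, the last term of (\ref{eq:complex}) is zero when $r$ divides $k$. This settles the untwisted types. Assume that $r$ does not divide $k$. If $\hg_{k\delta-\sigma_{ij}}\ne0$, then $k\delta-\sigma_{ij}$ is a real root, of squared length
$$|\sigma_{ij}|^2=|\alpha_j|^2+(1-a_{ij})|\alpha_i|^2 .$$
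We use the numbering of the nodes, the lists of real roots and the multiplicities given in \cite[\S4.8, Proposition 6.3 and Corollary 8.3]{Ka}. In type ${\rm A}_{2l}^{(2)}$ the length formula forces $\sigma_{ij}$ to be the sum of two orthogonal simple roots of intermediate length. Modulo $\delta$ these have the form $\epsilon_p-\epsilon_{p+1}$, while the long roots have the form $\pm2\epsilon_p$. So the last term is zero again. In the remaining types $\alpha_i$ and $\alpha_j$ must be short and $k\delta-\sigma_{ij}$ long, and we have:
$$
\begin{array}{|c||c|c|c|c|}\hline
\cA&{\rm A}_{2l-1}^{(2)}&{\rm D}_{l+1}^{(2)}&{\rm E}_6^{(2)}&{\rm D}_4^{(3)}\\\hline
\dim\hg_{k\delta}&l-1&1&2&1\\\hline
\mbox{short simple roots}&l&2&3&2\\\hline
\mbox{possible }\sigma_{ij}&\alpha_0+\alpha_1&\alpha_0+\alpha_l&\alpha_0+\alpha_2&2\alpha_0+\alpha_1,\ \alpha_0+2\alpha_1\\\hline
\end{array}
$$
In the last column at most one possibility occurs for each $k$, because the coefficient of $\alpha_0$ in a long root is divisible by $3$. Hence the target of $d^1$ has dimension at most one. On the other hand $k\delta-\alpha_i$ is a root whenever $\alpha_i$ is short, so $d^0$ is not surjective. By exactness $d^1\neq0$, and the lemma follows.
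\end{proof}

\section{The action of the loop algebra}\label{sec:flat}

We now construct a principal $B$-bundle over $X$ with an action of $\hg$. The starting point is that the vector fields tangent to the rulings satisfy the Serre relations, up to canonical terms of lower order.

\subsection{The Serre relations on $X$}

\begin{lemma}\label{lem:bol}
Let $v_i,v_j$ be generators of $T_i,T_j$ on an open set $U$, with $i\neq j$, and let $m=-a_{ij}$. There is a unique differential operator
$$D_{ij}(v_i)=v_i^{m+1}+c_mv_i^m+\dots+c_0,\qquad c_k\in\cO(U),$$
whose restriction to a general fiber $\Gamma_i$ kills the functions $\langle s,v_j\rangle$ for all $s\in H^0(\Gamma_i,T_j^\vee)$. Moreover, for some $c_{ij}\in\cO(U)$,
\begin{equation}\label{eq:bol}
D_{ij}(\ad v_i)\,v_j=c_{ij}v_i .
\end{equation}
\end{lemma}

\begin{proof}
The space $H^0(\Gamma_i,T_j^\vee)$ has dimension $m+1$. Applying Cramer's rule on the generic fiber, we obtain a unique operator with rational coefficients. We must show that they are regular, and it suffices to do so near a point where $T_i$ is a subbundle. Choose analytic coordinates $(u,w)\in\Delta\times W$ there, where $\Delta$ is a disc and $v_i=\partial_u$.

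The line bundle $T_j^{2}\otimes T_i^{m}$ has degree zero on $\Gamma_i$. After shrinking $Y_i$, it has a rational section $e$ with no zeros or poles on $X_i^\circ$. A disc $\Delta\times\{w\}$ which meets $X_i^\circ$ lies in a fiber of $\pi_i$, because these fibers are compact leaves. So the divisor of $e$ is locally a pull-back from $W$. Multiplying $v_j$ by a holomorphic unit does not affect the regularity of the operator, hence we may assume that $e=e_0(w)v_j^2v_i^m$.

Let $\zeta$ be an affine coordinate on the fiber containing a general disc $\Delta\times\{w\}$. On this disc the functions $\langle s,v_j\rangle$ are the linear combinations of
$$\zeta^k(\partial_u\zeta)^{-m/2},\qquad 0\leq k\leq m .$$
They span the $m$-th symmetric power of the space of solutions of $\psi''+\frac12S(\zeta)\psi=0$, where $S(\zeta)$ is the Schwarzian derivative. Hence the $c_k$ are universal polynomials in $S(\zeta)$ and its derivatives with respect to $u$. By the Kraus--Nehari inequality \cite{Ne}, an injective meromorphic function on the unit disc satisfies $|S(\zeta)|\leq6(1-|u|^2)^{-2}$. Since $\zeta$ is injective on $\Delta\times\{w\}$, this inequality and the Cauchy estimates bound the $c_k$ locally, uniformly in $w$. So they have no poles.

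Finally, let $y$ be a local function on $Y_i$. Then $v_i(y)=0$, and $dy$ defines a section of $T_j^\vee$ on each fiber. Thus the vector field $D_{ij}(\ad v_i)v_j$ sends $y$ to $D_{ij}(v_i)\langle dy,v_j\rangle=0$. As $T_i$ is saturated, (\ref{eq:bol}) follows.
\end{proof}

\subsection{Flat liftings}

Let $\hg(\cO)$ be the sheaf of formal sums $\sum_{k\geq k_0}\xi_k$, where $\xi_k$ is a regular function with values in the part of $\hg$ of height $k$. Define $\fb(\cO)$ likewise. We give $\cD=T_X\oplus\hg(\cO)$ the bracket
$$[v+\xi,w+\eta]=[v,w]+v(\eta)-w(\xi)+[\xi,\eta].$$

\begin{definition}
A {\it lifting} on an open set $U$ is a collection $\nabla$ of sections
$$\nabla_i=v_i+f_i+\eta_i\in\cD(U),\qquad i=1,\dots,n,$$
where $v_i$ generates $T_i$ and $\eta_i$ is a section of $\fb(\cO)$. Its {\it curvature} consists of the elements
$$R_{ij}=D_{ij}(\ad\nabla_i)\nabla_j-c_{ij}\nabla_i ,$$
which are sections of $\hg(\cO)$ by (\ref{eq:bol}). We denote by $R^\gamma$ the component of $(R_{ij})$ in $\bigoplus\hg_{\gamma-\sigma_{ij}}\otimes\cO(U)$. The lifting is {\it $k$-flat} if $R^\gamma=0$ whenever $\hgt\gamma\leq k$, and {\it flat} if its curvature vanishes.
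\end{definition}

By (\ref{eq:serre}), every lifting is $0$-flat. The group $B(U)$ acts on $\cD(U)$ by gauge transformations, and on liftings by
$$(b\cdot\nabla)_i=\alpha_i(b)\,b\nabla_ib^{-1}.$$
We claim that
\begin{equation}\label{eq:gauge}
R_{ij}(b\cdot\nabla)=\sigma_{ij}(b)\Ad(b)R_{ij}(\nabla).
\end{equation}
Indeed, $\ad\nabla_i$ defines a connection along $T_i$ on $\cD/\cO\nabla_i$. The sheaf $\hg(\cO)$ injects into this quotient, and $R_{ij}$ is obtained by applying $D_{ij}$ to the class of $\nabla_j$. If $v_i,v_j$ are replaced by $\lambda v_i,\mu v_j$, the uniqueness in Lemma \ref{lem:bol} shows that $D_{ij}$ is replaced by $\lambda^{m+1}\mu\,D_{ij}\circ\mu^{-1}$. So rescaling $\nabla_i,\nabla_j$ by $\lambda,\mu$ multiplies $R_{ij}$ by $\lambda^{m+1}\mu$, which gives (\ref{eq:gauge}).

\begin{proposition}\label{prop:flat}
Let $U$ be an open set on which all the $T_i$ are trivial. Then flat liftings exist on $U$, and $B(U)$ acts simply transitively on them.
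\end{proposition}

\begin{proof}
We prove the following statements for all such $U$, by induction on $k\geq0$. The proposition follows by passing to the limit.
\begin{itemize}
\item[(a$_k$)] There exist $k$-flat liftings. If $k\geq1$, every $(k-1)$-flat lifting can be made $k$-flat by changing its terms of height $k-1$.
\item[(b$_k$)] If $\nabla,\nabla'$ are $k$-flat, there is $b\in B(U)$, unique modulo $\exp(\hg_{>k})$, such that $b\cdot\nabla$ and $\nabla'$ have the same vector fields $v_i$ and the same terms of height less than $k$.
\end{itemize}
Both are clear for $k=0$. Let $k\geq1$, let $\nabla$ be $(k-1)$-flat, and let $\gamma=\sum n_i\alpha_i$ have height $k$. By (\ref{eq:gauge}),
$$R^\gamma(b\cdot\nabla)=\gamma(b)R^\gamma(\nabla).$$
Suppose now that we add to the $\eta_i$ terms of height at least $k-1$, with component $\varepsilon^\gamma$ in $\bigoplus\hg_{\gamma-\alpha_i}\otimes\cO(U)$. Then the lifting remains $(k-1)$-flat, and $R^\gamma$ changes by $d^1\varepsilon^\gamma$. In fact, the new terms contribute to $R^\gamma$ only through the longest bracket $(\ad\nabla_i)^{1-a_{ij}}\nabla_j$, and only when all its other entries are Chevalley generators.

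These two remarks and (b$_{k-1}$) show that the class of $R^\gamma$ in $\coker d^1\otimes\cO(U)$ depends only on the $v_i$, and is multiplied by $\prod\lambda_i^{n_i}$ when $v_i$ is replaced by $\lambda_iv_i$. So these classes glue to a global section of
$$\coker d^1\otimes\cO_X\Big(\sum n_iK_i\Big).$$
If $\gamma\in\Z\delta$, then $\coker d^1=0$ by Lemma \ref{lem:cohom}. Otherwise, by (\ref{eq:affine}), the line bundle has degree $-\langle\gamma,\alpha_i^\vee\rangle<0$ on the curves $\Gamma_i$ for some $i$, and so it has no nonzero sections. In both cases $R^\gamma$ lies in the image of $d^1$, which proves (a$_k$).

For (b$_k$) we may assume, by (b$_{k-1}$), that $\nabla$ and $\nabla'$ differ only in height at least $k-1$. The components $\varepsilon^\gamma$ of $\nabla'-\nabla$, for $\hgt\gamma=k$, lie in $\ker d^1$. By Lemma \ref{lem:cohom} their sum is $d^0c$ for a unique $c$ of height $k$. The action of $\exp c$ adds to $\nabla_i$ the term $[c,f_i]$ and terms of height at least $k$. This gives both existence and uniqueness.
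\end{proof}

\subsection{The bundle of flat liftings}

By Proposition \ref{prop:flat}, the flat liftings are the local sections of a principal $B$-bundle $\cY\to X$, with right action $\nabla\cdot b=b^{-1}\cdot\nabla$. The scheme $\cY$ is integral and separated. It is the inverse limit of the smooth varieties $\cY_k=\cY/\exp(\hg_{>k})$, and a vector field on $\cY$ will mean a derivation of its structure sheaf.

\begin{proposition}\label{prop:action}
The action of $\fb$ on $\cY$ extends to a $B$-equivariant homomorphism $\xi\mapsto\xi^\sharp$ from $\hg$ to the vector fields on $\cY$. Over $X_i^\circ$, the projection of $f_i^\sharp$ to $X$ spans $T_i$ at every point.
\end{proposition}

\begin{proof}
Let $\nabla$ be a flat lifting on $U$. Let $\cN_k\subset\cD|_U$ be the $\cO_U$-module spanned by the brackets of length at most $k$ in the $\nabla_i$, and let $\cN=\bigcup\cN_k$. The associated graded module is a Lie algebra over $\cO_U$, generated by the classes of the $\nabla_i$. By flatness they satisfy (\ref{eq:serre}), so there is a surjection $\fn\otimes\cO_U\to{\rm gr}\,\cN$. Taking the component of height $-k$ of a section of $\cN_k$ gives a left inverse. Hence both maps are isomorphisms, and so is the projection
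\begin{equation}\label{eq:N}
\cN\longrightarrow\hg(\cO)/\fb(\cO).
\end{equation}

Use $\nabla$ to identify $\cY|_U$ with $U\times B$. Consider the submodule of $T_\cY\oplus\hg(\cO_\cY)$ generated by $\cN$ and the vector fields tangent to $B$. It is closed under brackets. Let $\widetilde\cN$ be its image under the gauge transformation
$$w+\eta\longmapsto w+b^{-1}w(b)+\Ad(b^{-1})\eta,$$
where $b:U\times B\to B$ is the projection. Changing $\nabla$ by an element of $B(U)$ conjugates $\cN$ by that element. So $\widetilde\cN$ does not depend on $\nabla$, and it is a $B$-equivariant sheaf defined on all of $\cY$.

The projection $\widetilde\cN\to\hg(\cO_\cY)$ is an isomorphism: the vertical vector fields account for $\fb(\cO_\cY)$, and (\ref{eq:N}) accounts for the quotient. For $\xi\in\hg$, define $\xi^\sharp$ by the condition $\xi^\sharp+\xi\in\widetilde\cN$. For $\xi\in\fb$ this is the vector field given by the action of $B$. Since $\xi$ and $\eta$ are constant,
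$$[\xi^\sharp+\xi,\eta^\sharp+\eta]=[\xi^\sharp,\eta^\sharp]+[\xi,\eta],$$
so we have a homomorphism. Finally, $f_i^\sharp$ projects to $\alpha_i(b)^{-1}v_i$.
\end{proof}

\begin{lemma}\label{lem:Pi}
Over $X_i^\circ$ the action of $B$ extends to an action of $P_i$, with infinitesimal generators $\xi^\sharp$, for which $\cY|_{X_i^\circ}\to Y_i$ is a principal $P_i$-bundle. An element $p\in P_i$ carries $\xi^\sharp$ to $(\Ad(p^{-1})\xi)^\sharp$ for every $\xi\in\hg$.
\end{lemma}

\begin{proof}
The fields $\xi^\sharp$ with $\xi\in\Lie P_i=\C f_i\oplus\fb$ trivialize the tangent bundle along the fibers of $\cY|_{X_i^\circ}\to Y_i$. The inverse trivialization is a $B$-equivariant relative $1$-form, and it extends to a connection along $\pi_i$ on $\cY\times^BP_i$. The fibers of $\pi_i$ are projective lines. So this bundle with connection is the pull-back of a principal bundle $\cP\to Y_i$, as one sees on the finite dimensional quotients of $P_i$. The resulting $B$-equivariant map $\cY|_{X_i^\circ}\to\cP$ induces a map $X_i^\circ\to\cP/B$ of $\P^1$-fibrations which is \'etale on fibers. Both maps are therefore isomorphisms.

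The last assertion holds for $p\in B$ by equivariance. For $p=\exp(sf_i)$ it follows from Proposition \ref{prop:action} by differentiating in $s$, since $\ad f_i$ is nilpotent.
\end{proof}

\section{Bott-Samelson varieties}\label{sec:BS}

In this section we combine the actions of the $P_i$ into a birational action of $\hG$, and study the stabilizer of a general point.

\begin{notation}
For a sequence $\ell=(l_1,\dots,l_k)$ of indices, put $P_\ell=P_{l_1}\times\dots\times P_{l_k}$ and $\mu(p)=p_1\cdots p_k\in\hG$. The Bott-Samelson variety $Z_\ell=P_\ell/B^k$ is smooth and projective, and $\mu$ induces a morphism $Z_\ell\to\Fl$. Every finite dimensional subvariety of $\Fl$ lies in the image of one of these morphisms. For $y\in\cY$ we write
$$y\cdot p=(\cdots(y\cdot p_1)\cdots)\cdot p_k$$
whenever all the steps are defined. For fixed $p$, this is an isomorphism between dense open subsets of $\cY$.
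\end{notation}

Let $S$ be a smooth curve with a vector field $\partial$, and let $p:S\to P_\ell$ be a morphism. Put $g=\mu\circ p$ and $\Psi(y,s)=y\cdot p(s)$. By Lemma \ref{lem:Pi} and the Leibniz rule, every rational function $\psi$ on $\cY$ satisfies
\begin{equation}\label{eq:deriv}
\partial(\psi\circ\Psi)=\big((g^{-1}\partial g)^\sharp\,\psi\big)\circ\Psi .
\end{equation}

\begin{proposition}\label{prop:birat}
The birational map $y\mapsto y\cdot p$ depends only on $\mu(p)$. Hence $\hG$ acts birationally on $\cY$.
\end{proposition}

\begin{proof}
We first recall why $Z_\ell\to\Fl$ has connected fibers. Let $\ell'$ be $\ell$ without its last entry. The fiber over $q$ is isomorphic to the preimage in $Z_{\ell'}$ of the line of type $l_k$ through $q$. The image of $Z_{\ell'}$ is closed and $B$-stable, so by the Bruhat decomposition it meets this line in at most one point, or contains it. The claim follows by induction.

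It suffices to show that $p$ acts as the identity when $\mu(p)=1$. The action of such a $p$ depends only on its class in $Z_\ell$, and these classes form the fiber over the base point. A smooth curve mapping to this fiber lifts locally to a family $p(s)$ with $\mu(p(s))=1$. By (\ref{eq:deriv}) the birational map is constant along such a family. Since the fiber is connected and contains the class of $(1,\dots,1)$, the result follows.
\end{proof}

Let $y_0\in\cY$ lie over a general point $x_0\in X$. The image of $y_0\cdot p$ in $X$ defines a morphism
$$\varphi_\ell:Z_\ell^\circ\longrightarrow X$$
on the dense open subset $Z_\ell^\circ\subset Z_\ell$ where $y_0\cdot p$ is defined. This subset parametrizes the chains of fibers of types $l_1,\dots,l_k$ starting at $x_0$. As the rulings connect $X$, some $\varphi_\ell$ is dominant. By (\ref{eq:deriv}), the image of its differential is contained in the projection of the span of the $\xi^\sharp$. So these fields project onto the whole tangent space at a general point of $X$, and we may assume that they do so at $x_0$.

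\begin{notation}\label{not:stab}
Let $\fh\subset\hg$ be the subalgebra of those $\xi$ for which $\xi^\sharp$ vanishes at $y_0$. Then
\begin{equation}\label{eq:lattice}
\fh\cap\fb=0,\qquad\hg/(\fh+\fb)\simeq T_{x_0}X .
\end{equation}
Let $\Lambda\subset\hG$ be the subgroup of the elements whose action on the function field of $\cY$ maps the local ring $\cO_{\cY,y_0}$ onto itself. By Lemma \ref{lem:Pi}, $\Lambda$ normalizes $\fh$.
\end{notation}

A point of $\cY$ is determined by its local ring. Hence, for any two sequences $\ell,\ell'$ and any $[p]\in Z_\ell^\circ$, $[p']\in Z_{\ell'}^\circ$,
\begin{equation}\label{eq:fibers}
\varphi_\ell[p]=\varphi_{\ell'}[p']\quad\Longleftrightarrow\quad\mu(p')\in\Lambda\,\mu(p)\,B .
\end{equation}
In this sense $X$ is birational to $\Lambda\backslash\Fl$. The next lemma will provide elements of $\Lambda$.

\begin{lemma}\label{lem:integrate}
Let $S$ be a smooth connected affine curve with a nowhere vanishing vector field $\partial$, let $p:S\to P_\ell$ be a morphism, and put $g=\mu\circ p$. If $g^{-1}\partial g\in\fh\otimes\cO(S)$, then $g(s_0)^{-1}g(s_1)\in\Lambda$ for all $s_0,s_1\in S$.
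\end{lemma}

\begin{proof}
Let $\Psi(y,s)=y\cdot g(s_0)^{-1}g(s)$. This rational map is defined at the generic point of every slice $\cY\times\{s\}$, and it is the identity on the slice over $s_0$. We must check that it is defined at $(y_0,s_0)$.

Take $\psi\in\cO_{\cY,y_0}$, and expand $\psi\circ\Psi=\sum\psi_m\tau^m$ in a local parameter $\tau$ at $s_0$. By (\ref{eq:deriv}), each $\psi_m$ with $m>0$ is a linear combination of functions $\xi_1^\sharp\cdots\xi_q^\sharp\psi$ with $q\geq1$ and $\xi_1,\dots,\xi_q\in\fh$. So it is regular at $y_0$ and vanishes there. Write $\psi\circ\Psi=a/b$, with $a,b$ in the local ring of some $\cY_k\times S$ at the image of $(y_0,s_0)$. Pull back the identity $a=b\sum\psi_m\tau^m$ by a local section of $\cY\to\cY_k$ through $y_0$. We see that $b$ divides $a$ in the completed local ring, hence in the local ring itself. Thus $\psi\circ\Psi$ is regular at $(y_0,s_0)$, and it is constant along $\{y_0\}\times S$.

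The ring $\cO_{\cY,y_0}$ is the localization of a countably generated algebra at a maximal ideal. It follows that $g(s_0)^{-1}g(s)$ maps it into itself for all but countably many $s$. The inverses of these elements form a family whose Taylor coefficients at $s_0$ are again polynomials without constant term in fields $\xi^\sharp$, $\xi\in\fh$, as one sees by inverting the Taylor series. So the same argument applies to them, and $g(s_0)^{-1}g(s)\in\Lambda$ for all but countably many $s$. To conclude, choose an $s$ which works for both $s_0$ and $s_1$.
\end{proof}

\section{Arithmeticity of the stabilizer}\label{sec:curve}

We will now construct the Hecke datum, using only (\ref{eq:lattice}). The {\it initial term} of a nonzero element of $\hg$ is its component of lowest height. We call a subspace of $\hg$ {\it large} if it meets $\fb$ trivially, and its initial terms include all the nonzero elements of each sufficiently negative height. By (\ref{eq:lattice}), $\fh$ is large.

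\subsection{The intersection with the loop algebra}

\begin{proposition}\label{prop:large}
The ideal $\fh_0=\fh\cap\fL$ of $\fh$ is large.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:burnside}, every nonzero ideal of $\fh$ is large. So we assume that $\fh_0=0$, and look for a contradiction.

The $\K$-Lie algebra $\fh_\K=\K\otimes_\C\fh$ then has two realizations. First, $\rho$ embeds $\fh$ in $t\C[[t]]\partial_t$. Renaming the variable, we regard $\fh_\K$ as a subalgebra of $s\K[[s]]\partial_s$. Second, the inclusion of $\fh$ in $\hg$ extends to a $\K$-linear map
$$e:\fh_\K\longrightarrow\fL\oplus\K\,z\partial_z .$$
By the Leibniz rule, $e([x,y])=[e(x),e(y)]$ whenever $e(x),e(y)\in\fL$. The image of $e$ contains $\fL$. Indeed, fix a nonzero $x\in\fh$. For $y\in\fh$, the element $y-(\rho(y)/\rho(x))x$ lies in $\fL$, and it has the same initial term as $y$ if the height of that term is sufficiently negative.

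Choose $x_1,x_2,x_3\in\fh_\K$ which $e$ maps to an $\mathfrak{sl}_2$-triple of $\fL$, and let $\fs$ be the $\K$-subalgebra they generate. Then $e$ maps $\fs$ homomorphically onto $\mathfrak{sl}_2(\K)$. We will use the following identity for vector fields in one variable (cf. \cite{Ra}), which is checked by expanding:
\begin{equation}\label{eq:wr}
\sum_{\pi\in S_3}\sgn(\pi)\,\ad y_{\pi(1)}\ad y_{\pi(2)}\ad y_{\pi(3)}\,(y)=-2\Wr(y_1,y_2,y_3)\,y .
\end{equation}
Here $\Wr$ is the Wronskian of the coefficients. By the identity itself, it does not depend on the coordinate.

Let $R\subset\K[[s]]$ be the $\K$-algebra generated by the Wronskians of triples of elements of $\fs$. By (\ref{eq:wr}), $R$ acts on $\fs$ by polynomials in $\ad\fs$, so it also acts on the quotient $\mathfrak{sl}_2(\K)$. Applying (\ref{eq:wr}) to $\mathfrak{sl}_2=\langle\partial_u,u\partial_u,u^2\partial_u\rangle$, we see that this action is by scalars, and that the Wronskian of a basis is nonzero. We obtain a homomorphism $\chi:R\to\K$ with
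$$\chi(w)\neq0,\qquad w:=\Wr(x_1,x_2,x_3).$$
For $x\in\fs$ and $f\in R$, the function $x(f)$ acts as the commutator $[\ad x,f]$. It follows that $x(f)\in R$ and
\begin{equation}\label{eq:ker}
x(f)\in\ker\chi .
\end{equation}

Filter $\fh_\K$ by the spans of the elements of $\fh$ whose initial term has height at least $-m$. These spaces have dimension $O(m)$. Every element of $R$ raises the filtration by a bounded amount, and $\fs$ is a torsion free $R$-module. So any two elements of $R$ are algebraically dependent over $\K$. The series $w$ is nonzero and vanishes at $s=0$, hence it is transcendental over $\K$. Therefore
$$E=\K\big(w,x_1(w),x_2(w),x_3(w)\big)$$
is a function field in one variable over $\K$. It is stable under $d/dw$, hence under $x_i=x_i(w)\,d/dw$. Thus $\fs$ consists of derivations of $E$, and $R\subset E$.

Choose a valuation $\nu$ of $E/\K$ which is nonnegative on $R$ and has center $\ker\chi$. It is nontrivial, since $w-\chi(w)\ne0$, and so it is discrete. Take a nonzero $f\in\ker\chi$ with $\nu(f)$ minimal. By (\ref{eq:ker}) we have $\nu(x(f))\geq\nu(f)>0$ for every $x\in\fs$. In characteristic zero this means that the vector field $x$ vanishes at $\nu$. Computing $w$ in a local parameter at $\nu$, we find that the first row of the Wronskian matrix vanishes there. So $\nu(w)>0$, which contradicts $\chi(w)\neq0$.
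\end{proof}

\subsection{The curve and the group scheme}

The proof of the next statement follows the method of \cite{Os,Ab}.

\begin{proposition}\label{prop:curve}
Let $A=\{f\in\K\,|\,f\fh_0\subset\fh_0\}$. Then $A$ is a finitely generated $\C$-algebra, and its normalization is $\cO(C\setminus\{\infty\})$ for a smooth projective curve $C$ and a point $\infty\in C$. The completion of $F=\C(C)$ at $\infty$ is $\K$. Moreover $\fh_0$ is a finite $A$-module, and $(F\fh_0)\otimes_F\K=\fL$.
\end{proposition}

\begin{proof}
There is a multilinear noncommutative polynomial $c$ whose values on $d\times d$ matrices are all scalar, and not all zero (see \cite{Ra}). Choose homogeneous $M_1,\dots,M_q\in\End(\fg)$ with $c(M_1,\dots,M_q)\neq0$. Let $k_a\ll0$ be congruent to the degree of $M_a$ modulo $h$. By Lemma \ref{lem:burnside} and Proposition \ref{prop:large}, the associative algebra generated by $\ad\fh_0$ contains operators
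$$E_a=M_az^{k_a}+\mbox{higher terms}.$$
Then $c(E_1,\dots,E_q)$ is a scalar in $\C((z))$ of order $\sum k_a$. It preserves $\fL$ and $\fh_0$, so it belongs to $A$. Hence $A$ has elements with a pole of every sufficiently large order. On the other hand $A\cap t\C[[t]]=0$, because a high power of an element of this intersection sends any given element of $\fh_0$ into $\fh_0\cap\fb=0$.

Fix $f\in A$ with a pole of order $m>0$. The initial terms of $\fh_0$ span a graded $\C[t^{-m}]$-submodule of finite codimension in $\fn$, which is therefore free of rank $md$. Lift a homogeneous basis to $\fh_0$. Since $\fh_0\cap\fb=0$, we obtain a basis of $\fh_0$ over $\C[f]$, and it is also a basis of $\fL$ over $\C((1/f))$. In the same way, $A$ has a finite basis over $\C[f]$ which is a basis of $\K$ over $\C((1/f))$. So the fraction field $F$ of $A$ is finite over $\C(f)$, and
$$F\otimes_{\C(f)}\C((1/f))=\K .$$
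Thus $f$ has exactly one pole $\infty$ on the curve with function field $F$, and all the assertions follow.
\end{proof}

From now on $G$ denotes the simply connected $F$-group with Lie algebra $F\fh_0$. We write $C^\circ=C\setminus\{\infty\}$, and $\cO_x\subset F_x$ for the completions at a point $x\in C$.

\begin{proposition}\label{prop:model}
There are a Hecke datum $(C,\infty,\cG)$ with generic fiber $G$ and $\cG(\cO_\infty)=I$, and a finite set $D\subset C^\circ$, such that:
\begin{enumerate}
\item $H^0(C^\circ,\Lie\cG)\subset\fh$;
\item the action of $\Lambda$ on $\fL$ comes from an action on the pair $(C^\circ,\cG|_{C^\circ})$;
\item $\cG$ is semisimple over $C^\circ\setminus D$, and for $x\in D$ the group $\cG(\cO_x)$ lies in the pro-unipotent radical of an Iwahori subgroup $I_x\subset G(F_x)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The module $\fm=\cO(C^\circ)\fh_0$ is a vector bundle of Lie algebras on $C^\circ$. Let $D$ consist of the points where its Killing form degenerates, together with the zeros of the conductor of $A$. Over $C^\circ\setminus D$ let $\cG$ be the simply connected semisimple group scheme with Lie algebra $\fm$. At $\infty$ we take the Iwahori group scheme of $I$.

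Choose Iwahori subgroups $I_x$ for $x\in D$, and put $\fl=\fm(-kD)$ with $k\gg0$. Then $\fl\subset\fh_0$. For $x\in D$, the exponential series converges on the completion $\fl_x$, and $H_x=\exp\fl_x$ is a closed connected subgroup of finite codimension in the pro-unipotent radical of $I_x$.

This group is the set of $\cO_x$-points of a smooth affine model of $G$ with Lie algebra $\fl_x$. To see this, start from the Iwahori model. As long as $H_x$ does not surject onto the special fiber, replace the model by its dilatation along the image of $H_x$ (see \cite[\S3.2]{BLR}). The new model is smooth with connected fibers, and $H_x$ has smaller codimension in its group of $\cO_x$-points. When the process stops, the Lie algebra of the model is $\fl_x$ by Nakayama's lemma, and so its group of points is $H_x$.

Gluing these models we obtain $\cG$, which satisfies (1) and (3). The group $\Lambda$ acts semilinearly on $\fL$ and preserves $\fh_0$. Hence it preserves $A$, $F$, $\fm$, $D$ and $\fl$, and it permutes the groups $\cG(\cO_x)$, $x\in C^\circ$. A smooth affine model is determined by these groups, so (2) holds.
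\end{proof}

\section{Reconstructing the moduli space}\label{sec:moduli}

Let $\cM$ be the smooth algebraic stack of $\cG$-torsors, and let $\Theta=\cG(C^\circ)$. Gluing trivial torsors on $C^\circ$ and on the formal disc at $\infty$ defines a map $\Fl\to\cM$, which sends the lines $gP_i/B$ to the Hecke lines. We need two facts about it. They are standard in the absence of level structures, and we include the extension to our case.

Recall that $G$ is quasi-split over $F$, and that $G(F)$ and $G(F_x)$ are generated by the points of the unipotent radicals of two opposite Borel subgroups defined over $F$ (see \cite{St1,St2}). In particular, strong approximation holds for $G$ away from $\infty$.

\begin{lemma}\label{lem:unif}
A family of $\cG$-torsors parametrized by a scheme $V$ of finite type becomes trivial on $C^\circ\times V$ after an \'etale covering of $V$. Hence $\cM=[\Theta\backslash\Fl]$.
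\end{lemma}

\begin{proof}
For parahoric group schemes with simply connected semisimple generic fiber this is Heinloth's uniformization theorem \cite{He}. Let $\cG'$ be the parahoric model obtained from $\cG$ by putting $I_x$ at the points of $D$. We may assume that the induced family of $\cG'$-torsors is trivial on $C^\circ\times V$. Its reduction to $\cG$ is then given by a morphism from $V$ to the finite dimensional homogeneous variety $\prod_{x\in D}I_x/\cG(\cO_x)$.

By strong approximation $\cG'(C^\circ)$ acts transitively on this variety. As this group is a countable union of varieties, one of them dominates the orbit. By generic smoothness and translation, the orbit map has \'etale local sections everywhere. These sections give the required trivializations.
\end{proof}

\begin{lemma}\label{lem:conn}
Every element of $\Theta$ can be joined to the identity by a chain of irreducible curves in $\Theta$.
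\end{lemma}

\begin{proof}
We adapt an argument of Drinfeld (see \cite{LS}). Let $\Theta^0$ be the subgroup of the elements with this property, and let $\theta\in\Theta$. Writing $\theta$ as a product of unipotent elements of $G(F)$, we join it to the identity by a polynomial path in $\Theta_S=\cG(C^\circ\setminus S)$, for some finite set $S\supset D$. Consider the map
$$\Theta_S\longrightarrow W=\prod_{x\in S}G(F_x)/\cG(\cO_x).$$
Its fibers are the cosets of $\Theta$. By Lemma \ref{lem:unif} it has \'etale local sections over every finite dimensional subvariety of $W$. So $\Theta_S/\Theta^0\to W$ is a covering space in the classical topology, and our path lifts a loop in $W$. It is enough to show that $W$ is simply connected.

Affine Grassmannians and affine flag varieties of simply connected groups are simply connected. This deals with the factors with $x\notin D$. For $x\in D$, the factor is a fiber bundle over $G(F_x)/I_x$, whose fiber retracts onto a maximal torus of $I_x$. Since $G$ is simply connected and quasi-split, the fundamental group of this torus is generated by the coroots of subgroups $\SL_2(\C)\subset G(F_x)$. These loops are contractible in $\SL_2(\C)$, and the lemma follows.
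\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\theta:S\to\Theta$ be a morphism from a smooth connected curve. Its image in $\Fl$ lies in the image of some $Z_\ell$. So, after replacing $S$ by a finite cover, we can locally write $\Ad\theta=\mu\circ p$ with $p:S\to P_\ell$. By Proposition \ref{prop:model},
$$\theta^{-1}\partial\theta\in H^0(C^\circ,\Lie\cG)\otimes\cO(S)\subset\fh\otimes\cO(S).$$
Lemmas \ref{lem:integrate} and \ref{lem:conn} now give $\Ad\Theta\subset\Lambda$.

By Proposition \ref{prop:model}, $\Lambda$ is a group of automorphisms of $(C^\circ,\cG|_{C^\circ})$, and we have just seen that it contains the inner ones. It acts compatibly on $\Theta$ and on $\Fl$, hence on $\cM=[\Theta\backslash\Fl]$. We set $N=\Lambda/\Ad\Theta$.

The stack $\cM$ is smooth and connected, and it is covered by the images of the countably many $Z_\ell$. So one of them dominates $\cM$. Concatenating two sequences, we find $\ell$ such that both $Z_\ell\to\cM$ and $\varphi_\ell:Z_\ell^\circ\to X$ are dominant. Let $Z'\subset Z_\ell^\circ$ be a dense open subset which is smooth over $\cM$, and let $\cM'$ be its image.

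By (\ref{eq:fibers}), two points of $Z'$ have the same image in $X$ if and only if their images in $\cM$ lie in the same $N$-orbit. In particular the two pull-backs of $\varphi_\ell$ to $Z'\times_\cM Z'$ agree pointwise. This space is smooth, so they are equal, and $\varphi_\ell$ descends to a dominant morphism $\varphi:\cM'\to X$ satisfying (1).

For a general $[p]\in Z'$, the point $y_0\cdot p$ lies over $X_i^\circ$. By Lemma \ref{lem:Pi}, the map $q\mapsto(y_0\cdot p)\cdot q$ induces an isomorphism from $P_i/B$ onto a fiber of $\pi_i$. By (\ref{eq:fibers}), it agrees with the restriction of $\varphi$ to the Hecke line $\mu(p)P_i/B$, wherever the latter is defined. This proves (2).
\end{proof}

\section{Consequences for manifolds with several conic bundles}\label{sec:cons}

For the smallest affine matrix, Theorem \ref{thm:main} recognizes rank two vector bundles from two intersection numbers.

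\begin{corollary}\label{cor:ranktwo}
Let $X$ be a projective manifold connected by two rulings with $K_1\cdot\Gamma_2=K_2\cdot\Gamma_1=2$. Then $X$ is birational to a quotient $\cM/N$, where $\cM$ parametrizes rank two vector bundles with fixed determinant on a curve, with a line in the fiber at one point and a level structure at finitely many other points.
\end{corollary}

\begin{proof}
The group $G$ is a form of $\SL_2$ over $F$, so it is split by Tsen's theorem. Each $\cG(\cO_x)$ stabilizes a lattice in $F_x^2$, which is the standard one for almost all $x$. These lattices define a vector bundle $E$ and a homomorphism $\cG\to\SL(E)$, which is an isomorphism outside $D\cup\{\infty\}$.
\end{proof}

The theorem also gives information when the rulings do not connect $X$, or when their matrix is not affine. We need the following lemma, which is proved for conic bundles in \cite{GS}.

\begin{lemma}\label{lem:gcm}
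The Cartan matrix of rulings with pairwise distinct general fibers is a generalized Cartan matrix.
\end{lemma}

\begin{proof}
Clearly $a_{ii}=2$. For $j\neq i$, the bundle $T_j|_{\Gamma_i}$ maps nontrivially to the trivial normal bundle of $\Gamma_i$, so $a_{ij}\leq0$. Assume that $a_{ij}=0$. Then this map vanishes nowhere, so the divisors along which $T_i$ and $T_j$ coincide do not meet $\Gamma_i$. They are therefore tangent to $T_i$, hence to $T_j$, and they do not meet $\Gamma_j$. The proof of Lemma \ref{lem:bol} does not use the type of $\cA$, and it gives $[v_i,v_j]\in T_i+T_j$. Thus $T_i|_{\Gamma_j}$ is a constant subbundle of the normal bundle of $\Gamma_j$, and $a_{ji}=0$.
\end{proof}

\begin{corollary}\label{cor:fibration}
Let $X$ be a projective manifold with rulings whose general fibers are pairwise distinct. Assume one of the following:
\begin{enumerate}
\item $\sum n_iK_i\equiv0$ for some $n_i\geq0$, not all zero;
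\item the Cartan matrix is symmetric, has entries $\geq-2$, and is not positive definite.
\end{enumerate}
Then $X$ has a rational fibration whose general fiber is birational to a quotient $\cM/N$ as in Theorem \ref{thm:main}, the Hecke fibrations being induced by some of the given rulings.
\end{corollary}

\begin{proof}
In both cases some subset $J$ of the rulings has an indecomposable affine Cartan matrix. In case (1) take a connected component of the support of the relation, and use Lemma \ref{lem:gcm} and \cite[Corollary 4.3]{Ka}. In case (2) either some entry equals $-2$, or the diagram contains an extended diagram of type ${\rm A}$, ${\rm D}$ or ${\rm E}$ as a full subgraph.

By \cite[IV.4]{Ko} there is a rational fibration of $X$ which contracts the general fibers of the rulings in $J$, and whose general fiber is connected by them. The curves $\Gamma_i$, $i\in J$, avoid its indeterminacy locus, as well as the locus where some $T_j$ is not a subbundle. So these rulings induce rulings with the same Cartan matrix on a smooth projective model of the general fiber, and Theorem \ref{thm:main} applies.
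\end{proof}

Beyond this, Question \ref{q:main} remains open for matrices of indefinite type. There (\ref{eq:affine}) fails, so the obstructions in Proposition \ref{prop:flat} take values in line bundles which may have sections. We do not know whether they vanish.

\begin{thebibliography}{OSWW}

\bibitem[Ab]{Ab} R. Abedin, {\it Geometrization of solutions of the generalized classical Yang--Baxter equation and a new proof of the Belavin--Drinfeld trichotomy}, arXiv:2107.10722.

\bibitem[BLR]{BLR} S. Bosch, W. L\"utkebohmert and M. Raynaud, {\it N\'eron models}, Springer, 1990.

\bibitem[FF]{FF} B. L. Feigin and A. Fialowski, {\it On the cohomology of nilpotent loop algebras}, Dokl. Akad. Nauk SSSR {\bf 271} (1983), 813--816.

\bibitem[GS]{GS} I. Grojnowski and N. I. Shepherd-Barron, {\it Recognizing flag varieties and reductive groups}, arXiv:2509.03504.

\bibitem[He]{He} J. Heinloth, {\it Uniformization of $\mathcal G$-bundles}, Math. Ann. {\bf 347} (2010), 499--528.

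\bibitem[HM]{HM} J.-M. Hwang and N. Mok, {\it Uniruled projective manifolds with irreducible reductive $G$-structures}, J. Reine Angew. Math. {\bf 490} (1997), 55--64.

\bibitem[JL]{JL} T. Jiang and J. Li, {\it Homogeneity of convex rationally connected varieties}, arXiv:2612.40929.

\bibitem[Ka]{Ka} V. G. Kac, {\it Infinite dimensional Lie algebras}, third edition, Cambridge University Press, 1990.

\bibitem[Ko]{Ko} J. Koll\'ar, {\it Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[LS]{LS} Y. Laszlo and C. Sorger, {\it The line bundles on the moduli of parabolic $G$-bundles over curves and their sections}, Ann. Sci. \'Ecole Norm. Sup. {\bf 30} (1997), 499--525.

\bibitem[Ne]{Ne} Z. Nehari, {\it The Schwarzian derivative and schlicht functions}, Bull. Amer. Math. Soc. {\bf 55} (1949), 545--551.

\bibitem[OSWW]{OSWW} G. Occhetta, L. E. Sol\'a Conde, K. Watanabe and J. A. Wi\'sniewski, {\it Fano manifolds whose elementary contractions are smooth $\P^1$-fibrations: a geometric characterization of flag varieties}, Ann. Sc. Norm. Super. Pisa Cl. Sci. {\bf 17} (2017), 573--607.

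\bibitem[Os]{Os} V. Ostapenko, {\it Endomorphisms of lattices of a Lie algebra over formal power series field}, C. R. Acad. Sci. Paris S\'er. I {\bf 315} (1992), 669--673.

\bibitem[PR]{PR} G. Pappas and M. Rapoport, {\it Twisted loop groups and their affine flag varieties}, Adv. Math. {\bf 219} (2008), 118--198.

\bibitem[Ra]{Ra} Yu. P. Razmyslov, {\it Identities of algebras and their representations}, Transl. Math. Monogr. 138, Amer. Math. Soc., 1994.

\bibitem[St1]{St1} R. Steinberg, {\it Regular elements of semisimple algebraic groups}, Publ. Math. IH\'ES {\bf 25} (1965), 49--80.

\bibitem[St2]{St2} R. Steinberg, {\it Lectures on Chevalley groups}, Yale University, 1968.

\bibitem[Ta]{Ta} N. Tanaka, {\it On the equivalence problems associated with simple graded Lie algebras}, Hokkaido Math. J. {\bf 8} (1979), 23--84.

\end{thebibliography}

\end{document}
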